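\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cont}{\operatorname{cont}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
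\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[The Gross--Taylor expansion on the sphere]{The Gross--Taylor string expansion on the sphere and nonintersecting Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the gauge/string duality of Gross and Taylor for the partition function of $SU(N)$ Yang--Mills theory on the two-dimensional sphere. For every area $A>\pi^2$ the free energy has an asymptotic expansion to all orders in $1/N$, and the coefficient of $N^{2-2g}$ is an absolutely convergent sum over connected branched coverings of genus $g$. The range is sharp: we evaluate the genus zero sum in closed form and show that it converges if and only if $A$ is at least the Douglas--Kazakov critical value $\pi^2$. We also obtain the complete expansion of the lower large deviations of the maximal height of $N$ nonintersecting Brownian motions on the half-line. The proof combines loop equations for a discrete Gaussian ensemble with a saturated region and a univalence theorem for an explicit map built from Eisenstein series.
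\end{abstract}

\maketitle

\section{Introduction}

\subsection{Yang--Mills theory on the sphere}
Consider Yang--Mills theory with gauge group $SU(N)$ on a sphere of area $A>0$. Label the irreducible representations of $SU(N)$ by integer sequences $\la_1\ge\dots\ge\la_N$ with $\la_{\lceil N/2\rceil}=0$. Put $\ell_i=\la_i+\frac{N+1}{2}-i$, and let $\bar\ell$ be the average of the $\ell_i$. The partition function is
\begin{equation}\label{YM}
Z_N(A)=\sum_\la d_\la^2\,e^{-\frac{A}{2N}C(\la)},\qquad
d_\la=\prod_{i<j}\frac{\ell_i-\ell_j}{j-i},\qquad
C(\la)=\sum_{i=1}^N(\ell_i-\bar\ell)^2-\frac{N^3-N}{12}.
\end{equation}
Gross and Taylor \cite{GT1}, \cite{GT2} proposed in 1993 that, as $N\to\infty$, $\log Z_N(A)$ is the free energy of a string theory with coupling $1/N$. Let us describe their sum over surfaces. A \emph{worldsheet} of degree $d$ consists of the following data on the set of sheets $\{1,\dots,d\}$:
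\begin{enumerate}
\item a sign $o(j)=\pm1$ for each sheet;
\item sign-preserving permutations $\sigma_0,\sigma_\infty$ and sign-preserving transpositions $t_1,\dots,t_r$ such that $\sigma_0t_1\cdots t_r\sigma_\infty$ is the identity;
\item for each of $\sigma_0$ and $\sigma_\infty$, a partial matching of its positive cycles with its negative cycles, in which matched cycles have the same length;
\item a sequence of $h$ ordered pairs $(j,j')$ of sheets, where $j=j'$ is allowed.
\end{enumerate}
The permutations describe a branched covering of the sphere, and the signs orient its components. Each pair in (3) or (4) attaches a collapsed tube. If there are $f$ matched pairs of cycles in all, with lengths $k_1,\dots,k_f$, then the Euler characteristic and the weight of the worldsheet are
\begin{equation}\label{weight}
\chi=\cyc(\sigma_0)+\cyc(\sigma_\infty)-r-2h-2f,\qquad
\frac{(-A)^r}{r!}\,\frac{(A/2)^h}{h!}\prod_{(j,j')}o(j)o(j')\prod_{i=1}^f(-k_i),
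\end{equation}
where $\cyc$ counts cycles. The worldsheet is \emph{connected} if the data (2)--(4) link all the sheets together. Let $P_{g,d}(A)$ be $1/d!$ times the total weight of the connected worldsheets of degree $d$ with $\chi=2-2g$. This is a polynomial in $A$. The string free energy in genus $g$ is the series
\begin{equation}\label{Fg}
F_g(A)=\sum_{d=1}^\infty P_{g,d}(A)\,e^{-dA/2}.
\end{equation}
For example, $F_0(A)=2e^{-A/2}+(\frac12A^2-2A-1)e^{-A}+\cdots$.

\begin{theo}[Gauge/string duality on the sphere]\label{main}
Let $A>\pi^2$. Then the series \eqref{Fg} converges absolutely for every $g\ge0$, and for every $L\ge0$, as $N\to\infty$,
\begin{equation}
\log Z_N(A)=\sum_{g=0}^{L}N^{2-2g}F_g(A)+O(N^{-2L}).
\end{equation}
\end{theo}

The constant $\pi^2$ cannot be lowered. To explain this we introduce, for $|p|<1$, the functions
\begin{equation}\label{SH}
S(p)=\sum_{j=1}^\infty\frac{jp^j}{1-p^{2j}},\qquad H(p)=1+8\sum_{j=1}^\infty\frac{p^j}{(1+p^j)^2},
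\end{equation}
and we let $p=p(q)$ and $\xi=\xi(q)$ be the power series with $p(0)=0$ and $\xi(0)=1$ which solve
\begin{equation}\label{pxi}
\xi+2A\xi^2S(p)=1,\qquad q=p\,e^{A(\xi-1)/2}.
\end{equation}

\begin{theo}[The genus zero series and its threshold]\label{threshold}
For every $A$ we have the identity of power series
\begin{equation}\label{closed}
\sum_{d=1}^\infty d^2P_{0,d}(A)\,q^d=\frac14\,\xi^2\,pH'(p).
\end{equation}
The series $F_0(A)$ converges absolutely if $A\ge\pi^2$. Its terms are unbounded if $0<A<\pi^2$.
\end{theo}

Gross and Taylor obtained \eqref{Fg} by expanding the contribution of each representation with a fixed number of boxes. That step is an algebraic identity, recalled in Lemma \ref{GT}. The difficulty is to exchange the sum over representations with the limit $N\to\infty$. On the torus, where the factor $d_\la^2$ is absent, a rigorous expansion was obtained by Lemoine and Ma\"ida \cite{LeM}; see also \cite{No} for the combinatorics in fixed degree. On the sphere a typical representation has of order $N^2$ boxes, and those used in the formal computation carry a vanishing fraction of the sum.

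Douglas and Kazakov \cite{DK} found the leading order of the $U(N)$ free energy by a saddle point argument. They discovered a third order phase transition at $A=\pi^2$, and checked the first terms of their solution against the string rules. The leading order is rigorous \cite{BS}, \cite{LM}. The critical window was analyzed by Liechty \cite{Li}, and the associated orthogonal polynomials for $A>\pi^2$ by Liechty and Wang \cite{LW}. Taylor \cite{Ta} observed numerically that $F_0$ stops converging near $A=10$, and suggested that the true threshold is the Douglas--Kazakov point. Theorem \ref{threshold} confirms this. Asymptotic expansions for a broad class of discrete ensembles with saturated regions were recently established by Borot, Gorin and Guionnet \cite{BGG2}. To our knowledge, neither the identification of the coefficients with the string sums nor the domain of convergence of these sums has been proved before, even in genus zero. We make no claim about Wilson loops, or about $g\ge1$ at $A=\pi^2$.

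\subsection{The maximal height of nonintersecting Brownian motions}
Let $b_1(t)<\dots<b_N(t)$ be nonintersecting Brownian motions on the half-line which start at zero at time $0$ and return there at time $1$. Put $n=2N+1$ if the wall at zero is absorbing and $n=2N$ if it is reflecting. The formulas in \cite[Section 1.1]{Li} can be written together as
\begin{equation}\label{height}
\mathbb P\Big(\max_t b_N(t)<M\Big)=\frac{(2/\pi)^{N/2}(\pi/M)^{N(2n-2N-1)}}{\prod_{i=1}^N(n-2i)!}
\sum_\la\prod_{i<j}(\ell_i^2-\ell_j^2)^2\prod_{i=1}^N\ell_i^{2(n-2N)}e^{-\frac{\pi^2\ell_i^2}{2M^2}},
\end{equation}
where $\la$ runs over partitions with at most $N$ parts and $\ell_i=\la_i+\frac{n+1}2-i$. In the absorbing case the sum is proportional to the Yang--Mills partition function of $Sp(2N)$ \cite{FMS}. Set $A=\pi^2n/M^2$. The empty partition contributes
\begin{equation}
\mathbb P_0=\Big(\frac2\pi\Big)^{N/2}\Big(\frac\pi M\Big)^{N(2n-2N-1)}e^{-A(n^2-1)/48}\prod_{i=1}^N(n-2i)!
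\end{equation}
to \eqref{height}. A partition $\la$ with $r$ parts contributes $\mathbb P_0\,D_\la(n)^2e^{-A|\la|/2-A\cont(\la)/n}$, where $\cont(\la)=\sum_{(i,j)\in\la}(j-i)$ and
\begin{equation}
D_\la(n)=\prod_{i<j\le r}\frac{(\la_i-\la_j+j-i)(n+1+\la_i+\la_j-i-j)}{(j-i)(n+1-i-j)}\prod_{(i,j)\in\la}\frac{n-r-i+j}{r-i+j}.
\end{equation}
This is a rational function of $n$. We may therefore define polynomials $\widehat P_{k,d}(A)$ by expanding first in $q$ and then at $n=\infty$:
\begin{equation}\label{Phat}
\log\sum_\la D_\la(n)^2e^{-A\cont(\la)/n}q^{|\la|}=\sum_{d\ge1}q^d\sum_kn^{2-k}\widehat P_{k,d}(A).
\end{equation}
This is the formal expansion which is interpreted in \cite{NRS} and \cite{Ra}, in a slightly different normalization, as a sum over orientable and nonorientable worldsheets.

\begin{theo}[Lower large deviations of the maximal height]\label{walls}
Fix $A>\pi^2$ and let $M=\pi\sqrt{n/A}$. Only $k\ge0$ occur in \eqref{Phat}, and each series $\widehat F_k(A)=\sum_d\widehat P_{k,d}(A)e^{-dA/2}$ converges absolutely. Moreover $\widehat F_0=F_0/2$, and for either wall and every $L$, as $N\to\infty$,
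\begin{equation}
\log\mathbb P\Big(\max_tb_N(t)<M\Big)=\log\mathbb P_0+\sum_{k=0}^{L-1}n^{2-k}\widehat F_k(A)+O(n^{2-L}).
\end{equation}
\end{theo}

Liechty \cite{Li} proved that the maximal height has GOE Tracy--Widom fluctuations about $\sqrt{2N}$. Theorem \ref{walls} covers every fixed ratio $M/\sqrt n<1$. The leading term was computed in \cite{FMS} and \cite{SMCF}.

\subsection{A deformed discrete Gaussian ensemble}
We treat the two models together. In the \emph{unitary case} we put $n=N$, $\beta=1$ and $|\la|=\sum|\la_i|$. In the \emph{half-line case} we put $\beta=1/2$, and $|\la|$ is the size of the partition. The main device is to separate the exponentials in \eqref{Fg} from the area which appears in the polynomials. Let $q_*=e^{-A/2}$, and define
\begin{equation}\label{Zq}
\cZ_n(q)=\sum_\la\wt(\la),\qquad
\wt(\la)=\begin{cases}(q/q_*)^{|\la|}\,d_\la^2\,e^{-AC(\la)/2n}&\text{(unitary)},\\
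q^{|\la|}\,D_\la(n)^2\,e^{-A\cont(\la)/n}&\text{(half-line)},\end{cases}
\end{equation}
with the same ranges of $\la$ as in \eqref{YM} and \eqref{height}. The original models correspond to $q=q_*$.

Write $\hbar=1/n$ and $q=q_*e^{-c}$. In the half-line case extend $\la$ to $n$ coordinates by $\la_{n+1-i}=-\la_i$. In both cases we then have $n$ particles $x_i=\hbar(\la_i+\frac{n+1}2-i)$ on a lattice of mesh $\hbar$, with center of mass $\mu=\hbar\sum x_i$. With $V(x)=\frac A2x^2+c|x|$, the weight is proportional to
\begin{equation}\label{gas}
\prod_{i<j}(x_i-x_j)^2\,e^{-n\sum V(x_i)+n^2A\mu^2/2}
\qquad\text{or}\qquad
\prod_{i<j}(x_i-x_j)\prod_{x_i>0}x_i^{-1}\,e^{-\frac n2\sum V(x_i)},
\end{equation}
respectively. In the second case $\mu=0$.

\begin{prop}[Asymptotics of the deformed ensemble]\label{key}
Let $A>\pi^2$. There are $R>q_*$ and, in each of the two cases, functions $\cF_0,\cF_1,\dots$ which are holomorphic in $|q|<R$ and vanish at $0$, such that for every $L$
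\begin{equation}\label{keyexp}
\log\cZ_n(q)=\sum_{k=0}^{L-1}n^{2-k}\cF_k(q)+O(n^{2-L})
\end{equation}
uniformly for $q\in[0,q_*]$. Moreover $(q\partial_q)^2\cF_0=\frac\beta4\xi^2pH'(p)$.
\end{prop}

The same analysis shows how Theorem \ref{main} has to be modified for $U(N)$. For $\alpha\in\R$ let
\begin{equation}
Z_N^{U}(A;\alpha)=\sum_\ell\prod_{i<j}\Big(\frac{\ell_i-\ell_j}{j-i}\Big)^2\exp\Big\{-\frac A{2N}\Big(\sum_i\ell_i^2-\frac{N^3-N}{12}\Big)\Big\},
\end{equation}
where $\ell_1>\dots>\ell_N$ lie in $\frac{N+1}2+\alpha+\Z$. For $\alpha=0$ this is the $U(N)$ partition function. Up to an elementary factor it is the partition function of the discrete Gaussian orthogonal polynomial ensemble of \cite{Li}.

\begin{theo}[The theta factor for $U(N)$]\label{theta}
Let $A>\pi^2$, and let $Q\in(0,1)$ be the solution of $\pi^2H(Q)=A$. Then
\begin{equation}
Z_N^U(A;\alpha)=e^{N^2F_0(A)+F_1(A)}\bigg(\sqrt{\frac{2\pi}A}\sum_{j\in\Z}Q^{j^2/2}e^{2\pi ij\alpha}+o(1)\bigg).
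\end{equation}
\end{theo}

The dependence on $\alpha$ reflects the discrete Gaussian law of the winding number found in \cite{LW}.

We first deduce the main theorems from Proposition \ref{key}: Theorems \ref{main} and \ref{walls} in section 2, and Theorem \ref{threshold} in section 3. Section 3 also contains the univalence result, Lemma \ref{inverse}, whose proof does not use the proposition. In section 4 we expand the correlation functions for real $q$. We use the loop equations of Nekrasov \cite{Ne}, adapting the method of \cite{BGG1} and \cite{BGG2}. In section 5 we continue the coefficients to complex $q$, by an induction modeled on topological recursion \cite{EO}. Section 6 completes the proofs of Proposition \ref{key} and Theorem \ref{theta}.

\section{Proof of Theorems \ref{main} and \ref{walls}}

The following identity is due to Gross and Taylor \cite{GT2}. A proof is included in Appendix \ref{appGT}.

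\begin{lem}\label{GT}
In the unitary case, if $N\ge2d+2$, the coefficient of $q^d$ in $\log\cZ_N(q)$ is the convergent series $\sum_{g\ge0}N^{2-2g}P_{g,d}(A)$.
\end{lem}

We also need a crude bound for small complex $q$. Moving a particle by one site, together with its mirror image in the half-line case, multiplies $d_\la$ or $D_\la(n)$ by a product of factors $1\pm\hbar/(x_i-x_j)$ over the particles which do not move. This product is at most $\prod_{j<n}(1+1/j)=n$. The Gaussian factor in \eqref{YM} or \eqref{height} is largest for $\la=\emptyset$, and there are at most $4^d$ configurations with $|\la|=d$. Hence
\begin{equation}\label{small}
|\cZ_n(q)-1|\le\sum_{d\ge1}\big(4n^2|q|/q_*\big)^d.
\end{equation}

Let $r_n(q)$ be the remainder in \eqref{keyexp}, with $L\ge2$. By \eqref{small}, for large $n$ it is holomorphic and $O(1)$ on the disc $|q|\le n^{-3}$. On the positive radius of this disc it is $O(n^{2-L})$. The harmonic measure of that radius, seen from any point of $|q|\le n^{-3}/2$, is at least an absolute constant $\vartheta>0$. The two-constants theorem and Cauchy's estimate therefore give
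\begin{equation}
[q^d]\,r_n=O\big(n^{3d-\vartheta(L-2)}\big),
\end{equation}
where $[q^d]$ denotes the Taylor coefficient. Since $L$ is arbitrary, for each fixed $d$ we obtain the asymptotic expansion
\begin{equation}
[q^d]\log\cZ_n\sim\sum_{k\ge0}n^{2-k}\,[q^d]\cF_k.
\end{equation}
Compare this with Lemma \ref{GT} and with \eqref{Phat}. Asymptotic expansions are unique, so in the unitary case $\cF_{2g+1}=0$ and $[q^d]\cF_{2g}=P_{g,d}(A)$. In the half-line case $[q^d]\cF_k=\widehat P_{k,d}(A)$, and no negative $k$ occurs.

The Taylor series of $\cF_k$ converges absolutely at $q_*$, because $q_*<R$. Both theorems now follow from \eqref{keyexp} at $q=q_*$. The relation $\widehat F_0=F_0/2$ follows from the last statement of Proposition \ref{key}. \qed

\section{Proof of Theorem \ref{threshold}}

\subsection{Inversion of the equations \eqref{pxi}}
Introduce the variables
\[
p=e^{-\ep},\qquad u=1/\ep,\qquad Q=e^{-2\pi^2u},\qquad \eta=A\xi/2.
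\]
Then \eqref{pxi} reads
\begin{equation}\label{eta}
2\eta+8\eta^2S(p)=A,\qquad c=\ep-\eta.
\end{equation}
In terms of the Eisenstein series $E_2(p)=1-24\sum_j jp^j/(1-p^j)$ we have $24S(p)=E_2(p^2)-E_2(p)$ and $3H(p)=4E_2(p^2)-E_2(p)$. The transformation law $E_2(e^{-\ep})=12u-4\pi^2u^2E_2(e^{-4\pi^2u})$ gives
\begin{equation}\label{modular}
S(p)=\frac{\pi^2u^2}8H(Q)-\frac u4,\qquad H(p)=32\pi^2u^2S(Q)+4u.
\end{equation}
Substituting $\eta=(1-cu)/u$ in \eqref{eta}, we find
\begin{equation}\label{dual}
A=2c(1-cu)+\pi^2(1-cu)^2H(Q).
\end{equation}

We work in the domain
\begin{equation}
\cD=\Big\{re^{i\theta}:\ 0\le\theta\le2\pi,\ 0\le r<e^{-\sqrt{\theta(2\pi-\theta)}}\Big\},
\end{equation}
which has a cusp at $p=1$. Its upper half is bounded by the segment $[-e^{-\pi},1]$ and by the arc
\begin{equation}\label{arc}
u=t+\frac i{2\pi},\qquad t\ge\frac1{2\pi}.
\end{equation}
The reason for this choice is that $Q=-e^{-2\pi^2t}$ is real on the arc. As $p\to1$ in $\overline\cD$, $\Re u$ tends to infinity while $|\Im u|\le1/(2\pi)$.

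\begin{lem}\label{inverse}
Let $A>\pi^2$. There is $R>q_*$ such that $p(q)$ and $\xi(q)$ are holomorphic in $|q|<R$. In this disc $p$ is univalent with values in $\cD$, and
\begin{equation}\label{xi}
\xi=\frac2{1+\sqrt{1+8AS(p)}},
\end{equation}
where the square root has positive real part.
\end{lem}

\begin{proof}
\emph{Step 1: the square root.} The series $S$ and $(H-1)/8$ begin with $p$, and their $j$th coefficients are at most $j^2$ in modulus. Since $e^{-\pi}<1/20$ and $\sum_{j\ge2}j^320^{1-j}<1/2$,
\begin{equation}\label{deriv}
\tfrac12<S'(p)<\tfrac32\quad\text{and}\quad H'(p)>0\qquad\text{for }-e^{-\pi}\le p\le0.
\end{equation}
On the arc \eqref{arc}, formula \eqref{modular} gives $8\pi\Im S(p)=\pi^2tH(Q)-1$. At $t=1/(2\pi)$ the point $p=-e^{-\pi}$ is real. It follows that $H(-e^{-\pi})=2/\pi$, and then that $S(-e^{-\pi})=-1/(8\pi)$. By \eqref{deriv}, on the rest of the arc
\begin{equation}\label{Hbounds}
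2/\pi<H(Q)<1,\qquad \pi^2tH(Q)>1.
\end{equation}
Thus $\Im S>0$ there. Also $\liminf\Im S\ge0$ as $p\to1$ in the upper half of $\cD$, by \eqref{modular}. The minimum principle shows that $\Im S>0$ throughout this upper half.

Consequently $1+8AS(p)$ lies in $(-\infty,0]$ only on a slit $[-e^{-\pi},p_0]$ with $p_0<0$. On the slit domain $\cD'$ we define $\xi$ by \eqref{xi}, and we consider the holomorphic function
\[
\zeta(p)=pe^{\eta}=e^{-c}=q/q_*.
\]

\emph{Step 2: the slit.} For $p=-x$ on either side of the slit, the quadratic equation in \eqref{eta} has conjugate roots, so $\Re\eta=1/(8|S(-x)|)$. By \eqref{deriv}, the function $|S(-x)|\log(1/x)$ has derivative greater than $\pi/2-3/2>0$ on $(0,e^{-\pi}]$. It equals $1/8$ at $x=e^{-\pi}$. Hence $|\zeta|>1$ on the slit, except at $-e^{-\pi}$, where $|\zeta|=1$.

\emph{Step 3: the arc.} Suppose that $c=iy$, with $y$ real, at a point of \eqref{arc} with $t>1/(2\pi)$. The imaginary part of \eqref{dual} is
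\[
2y\Big(1+\frac y{2\pi}\Big)\big(1-\pi^2tH(Q)\big)=0.
\]
By \eqref{Hbounds}, $y=0$ or $y=-2\pi$. In the first case \eqref{dual} gives $A=\pi^2H(Q)<\pi^2$. In the second it gives
\[
A=4\pi^2t\big(2-\pi^2tH(Q)\big)\le4/H(Q)<2\pi.
\]
Both are impossible, so $\Re c$ does not vanish on the open arc. As $p\to1$ in $\overline\cD$, formulas \eqref{modular} and \eqref{xi} give
\begin{equation}\label{cusp}
c=\big(1-\sqrt A/\pi\big)u^{-1}+O(u^{-2}).
\end{equation}
Therefore $\Re c<0$, that is $|\zeta|>1$, near the cusp and along the whole open arc. The lower arc is symmetric.

\emph{Step 4: inversion.} All boundary values of $\zeta$ on $\cD'$ have modulus at least one. Thus $\zeta$ is a proper map from $\Omega=\{p\in\cD':|\zeta|<1\}$ to the unit disc. Its only zero is the simple zero at $p=0$, so it is a conformal bijection.

We claim that $\overline\Omega\subset\cD'$. By Steps 2 and 3, only the point $-e^{-\pi}$ needs to be excluded. The inverse map is univalent, real on the real axis, and increasing at $0$, so it preserves the upper half-plane. There $\Im\eta=\arg\zeta-\arg p$, with both arguments in $(0,\pi)$. Hence $|\Im\eta|<\pi$ on $\Omega$. But at $-e^{-\pi}$ equation \eqref{eta} gives $|\Im\eta|=\sqrt{\pi A-\pi^2}>\pi$. This proves the claim.

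Finally, $\zeta$ is injective and has no critical point on $\overline\Omega$, since otherwise some point of the open unit disc would have two preimages in $\cD'$. It is therefore injective near $\overline\Omega$, and its inverse extends to a larger disc.
\end{proof}

\subsection{Critical and subcritical areas}
For $A>\pi^2$, identity \eqref{closed} follows from Proposition \ref{key} and section 2. The Taylor coefficients of both sides are polynomials in $A$, so it holds for all $A$. Put $\gamma=cu$, so that $\xi=2(1-\gamma)/(Au)$. By \eqref{modular} and $p\,\partial_p=u^2\partial_u$, the right side of \eqref{closed} equals
\begin{equation}\label{hu}
h(u)=\frac{(1-\gamma)^2}{A^2}\Big(4+64\pi^2uS(Q)-64\pi^4u^2QS'(Q)\Big).
\end{equation}

For $\pi^2<A\le\pi^2+1$ this function is uniformly bounded on $\cD'$. Near the cusp this follows from \eqref{cusp} and \eqref{hu}, and elsewhere from $|\xi|\le2$. Cauchy's estimate on $|q|=q_*$ gives $|P_{0,d}(A)|e^{-dA/2}\le Cd^{-2}$. Letting $A\downarrow\pi^2$, we obtain absolute convergence at the critical area.

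Now let $0<A<\pi^2$, and suppose that the terms of $F_0(A)$ are bounded. Then the left side of \eqref{closed} is a holomorphic function $B(c)$ in $\Re c>0$. For real $u>0$ let $\eta$ be the positive root of \eqref{eta}. Since $2\ep+8\ep^2S(p)=\pi^2H(Q)>A$, we have $\eta<\ep$, and so $c(u)>0$. The identity
\begin{equation}\label{Bh}
B(c(u))=h(u)
\end{equation}
holds for small $u>0$, and hence for all $u>0$.

Apply the implicit function theorem to \eqref{dual}. For large $\Re u$ it expresses $\gamma$ as a convergent power series in $1/u$ and $Q$. The constant term is $\gamma_0=1-\sqrt A/\pi\in(0,1)$, and the coefficient of $Q$ is $4(1-\gamma_0)$. Put
\[
\nu=-\frac{\gamma_0}{8\pi^2(1-\gamma_0)},\qquad \mathcal U=\{u:\ \Re u>u_0,\ |uQ|<2|\nu|\}.
\]
For large $u_0$ the set $\mathcal U$ is connected, because $|uQ|$ decreases to zero as $u$ moves to the right. On this set $\Re c=|u|^{-2}(\gamma_0\Re u+O(1))>0$. Thus \eqref{Bh} holds on $\mathcal U$.

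By Picard's theorem the equation $ue^{-2\pi^2u}=\nu$ has infinitely many solutions $u_j$, and necessarily $\Re u_j\to\infty$. Put $u=u_j+z$ with $|z|\le1/100$. For large $j$ these points lie in $\mathcal U$, and uniformly in $z$,
\[
u^2c'(u)\to-\gamma_0\big(1-e^{-2\pi^2z}\big),\qquad
\frac{h(u)}{u_j}\to-\frac{64\pi^4(1-\gamma_0)^2\nu}{A^2}\,e^{-2\pi^2z}.
\]
By Hurwitz's theorem, for large $j$ the function $c'$ has a zero near $u_j$, while $h'$ has none there. This contradicts \eqref{Bh}. \qed

\section{Analysis of the loop equations}

From now on $A>\pi^2$ is fixed, and $R$ is as in Lemma \ref{inverse}. Positive constants $C$ and $c_0$ are independent of $n$ and of $q\in(0,q_*]$.

\subsection{The equilibrium measure}
For $|\Re v|<\Re\ep$ define
\begin{equation}
X(v)=\frac12\coth\frac v2+2\sum_{j\ge1}\frac{p^j\sinh jv}{1+p^j},\qquad \Psi(v)=\sum_{j\ge1}\frac{\sinh jv}{\sinh j\ep}.
\end{equation}
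For $p\in(0,1)$, let $K$ and $E$ be the complete elliptic integrals with nome $p^{1/2}$ and modulus $\mathsf k$. On the line $v=\ep/2+i\theta$ we recognize the Fourier series of Jacobi's functions $\operatorname{dn}$ and $\operatorname{Z}$ (see \cite[Chapter XXII]{WW}):
\begin{equation}\label{line}
\begin{aligned}
X&=\frac12+\sum_{j\ge1}\frac{\cos j\theta}{\cosh(j\ep/2)}=\frac K\pi\operatorname{dn}\frac{K\theta}\pi,\\
2\Psi-X+\frac12&=i\sum_{j\ge1}\frac{\sin j\theta}{\sinh(j\ep/2)}=\frac{iK}\pi\operatorname{Z}\Big(\frac{K\theta}\pi\Big).
\end{aligned}
\end{equation}
Thus $X$ is an odd elliptic function of order two, with periods $2\ep$ and $2\pi i$, and
\begin{equation}\label{ode}
X'^2=(X^2-e_1^2)(X^2-e_2^2),\qquad 2\Psi'-X'=X^2-KE/\pi^2.
\end{equation}
Here $e_1=X(\ep/2)=\vartheta_3^2/2$, $e_2=X(\ep/2+i\pi)=\vartheta_4^2/2$ and $e_1^2-e_2^2=\vartheta_2^4/4$. These three expressions in the theta constants are holomorphic and nonzero for $0<|p^{1/2}|<1$.

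The first equation in \eqref{ode} gives $X=v^{-1}+\frac16(e_1^2+e_2^2)v+\cdots$. The constant term of the second at $v=0$ then gives the first of the identities
\begin{equation}\label{Sid}
4S=\frac{e_1^2+e_2^2}2-\frac{KE}{\pi^2},\qquad pS'=\frac{(e_1^2-e_2^2)^2}{16}-4S^2.
\end{equation}
The second identity follows by differentiating the first. One uses $e_1=K/\pi$, $e_2=\mathsf k'K/\pi$ and the classical formulas
\[
\mathsf k\mathsf k'^2\frac{dK}{d\mathsf k}=E-\mathsf k'^2K,\qquad \mathsf k\frac{dE}{d\mathsf k}=E-K,\qquad p\frac{d\mathsf k}{dp}=\frac{\mathsf k\mathsf k'^2K^2}{\pi^2}.
\]

For $0<|q|<R$ put
\begin{equation}
a=\xi e_1,\qquad b=\xi e_2,\qquad s=\frac{a^2+b^2}2,\qquad m=\frac{A(a^2-b^2)}4.
\end{equation}
The functions $a$ and $b$ are holomorphic in $\sqrt q$. They are exchanged when $\sqrt q$ changes sign, and both equal $1/2$ at $q=0$. Differentiating \eqref{pxi} and using \eqref{Sid}, we obtain
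\[
\frac pq\frac{dq}{dp}=\frac{1-m^2}{\xi(2-\xi)}.
\]
Lemma \ref{inverse} therefore has the following consequence, on which section 5 depends:
\begin{equation}\label{nondeg}
ab\,(a^2-b^2)(1-m^2)\ne0\qquad\text{for }0<|q|<R.
\end{equation}

Now let $q\in(0,q_*]$. Then $p,\xi\in(0,1)$, $0<b<a$ and $c\ge0$. Also $0<m<1$, by \eqref{nondeg} and continuity from $q=0$. The map $x=\xi X(v)$ sends the rectangle $|\Re v|<\ep/2$, $|\Im v|<\pi$ conformally onto $\widehat\C\setminus[-a,a]$. The lower half of the rectangle goes to the upper half-plane, the right side to $[b,a]$, and the horizontal sides to $[-b,b]$. Define
\begin{equation}
G(x)=v+A\xi\Psi(v),\qquad y(x)=G(x)-\tfrac12V'(x),\qquad w(x)=\sqrt{(x^2-a^2)(x^2-b^2)}.
\end{equation}
Here $V'(x)$ means $Ax\pm c$ for $\pm\Re x>0$, and $w\sim x^2$ has cuts on $\pm[b,a]$. The function $G$ is odd, and $G=1/x+O(x^{-3})$ by \eqref{pxi}. Since $dx/w=-dv/\xi$, formulas \eqref{ode}, \eqref{Sid} and \eqref{pxi} give
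\begin{equation}\label{yprime}
y'(x)=-\frac{1+\frac A2(x^2-s)}{w(x)}.
\end{equation}
The numerator increases from $1-m$ to $1+m$ on $[b,a]$.

It follows that $G(x)=\int\rho(t)(x-t)^{-1}dt$, where $\rho=-\frac1\pi\Im G(\cdot+i0)$ is an even probability density. It equals $1$ on $[-b,b]$, decreases strictly on $[b,a]$, and vanishes beyond $a$. By \eqref{line} and $c=\ep-\eta$, the boundary values of $y$ on $[b,a]$ are $\mp i\pi\rho$.

Let $\Phi(x)=V(x)-2\int\log|x-t|\,\rho(t)\,dt$, so that $\Phi'=-2\Re y$. Then
\begin{equation}\label{EL}
\Phi'=0\ \text{ on }[b,a],\qquad \Phi'>0\ \text{ on }(0,b)\cup(a,\infty).
\end{equation}
Indeed, \eqref{yprime} shows that $\Phi''>0$ on $(a,\infty)$. On $(0,b)$, where $w<0$, it shows that $\Phi''$ changes sign at most once and is negative near $b$, while $\Phi'(0+)=c\ge0$ and $\Phi'(b)=0$. By \eqref{EL}, $\rho$ satisfies the variational inequalities for the energy
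\begin{equation}\label{energy}
-\iint\log|x-t|\,\rho(x)\rho(t)\,dx\,dt+\int V\rho\,dx,
\end{equation}
and so it minimizes this energy among probability densities bounded by $1$.

\subsection{Localization}
Let $\rho_\la$ be the indicator function of $\bigcup_i[x_i-\hbar/2,x_i+\hbar/2]$, which is a probability density. Fix $0<b_0<\min b$ and $a_0>\max a$, where the extrema are over $q\in[0,q_*]$, and put $J=[b_0,a_0]$. Let $\Lambda$ be the set of $\la$ for which $\rho_\la-\rho$ is supported in $J\cup(-J)$. This set does not depend on $q$. The next lemma is proved in Appendix \ref{appconc}.

\begin{lem}\label{conc}
For any such $J$ and all large $n$, the following holds with probability at least $1-e^{-c_0n}$ under the measure $\wt(\la)/\cZ_n(q)$. We have $\la\in\Lambda$, and the $1$-Wasserstein distance between $\rho_\la$ and $\rho$ is at most $Cn^{-1/8}$.
\end{lem}

We write $\langle\cdot\rangle$ for the expectation conditioned on $\Lambda$, and we study the random function
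\begin{equation}
\ph(x)=\int\frac{\rho_\la(t)-\rho(t)}{x-t}\,dt+\frac{A\mu}2.
\end{equation}
On compact subsets of $\widehat\C\setminus(J\cup-J)$ it is bounded, and Lemma \ref{conc} gives
\begin{equation}\label{apriori}
\big\langle|\ph(x)|^k\big\rangle=O(n^{-k/8}).
\end{equation}

Let $\Ga_+$ be a positively oriented contour around $J$ in the right half-plane, let $\Ga_-$ be its image under $x\mapsto-x$, and let $\Ga=\Ga_+\cup\Ga_-$. For a function with expansion $f=f_0+f_1/x+f_2/x^2+\cdots$ at infinity, set
\begin{equation}\label{Ls}
L_1f=f_1,\qquad L_2f=f_0-\frac A2f_2,\qquad L_3f=\frac1{2\pi i}\oint_{\Ga_+}f\,dx.
\end{equation}
Let $\cH$ be the space of holomorphic functions on $\widehat\C\setminus(J\cup-J)$ which are annihilated by $L_1$, $L_2$ and $L_3$. Both $\rho_\la$ and $\rho$ give mass $1/2$ to each half-line, and their means are $\mu$ and $0$. Hence $\ph\in\cH$.

The functions $x/w$, $1/w$ and $y'$ form a basis of the polynomials of degree at most two divided by $w$. In this basis the functionals \eqref{Ls} are triangular:
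\begin{equation}\label{triang}
L_1\frac xw=1;\qquad L_1\frac1w=0,\quad L_2\frac1w=-\frac A2;\qquad L_1y'=L_2y'=0,\quad L_3y'=-1.
\end{equation}
The last value comes from the jump of $G$ across $(-b,b)$.

\begin{lem}\label{linear}
Let $f\in\cH$, let $h$ be holomorphic near $\Ga$, and suppose that $w(f+h)$ extends holomorphically to the interior of $\Ga$. Then, outside $\Ga$,
\begin{equation}
f=\cK h:=\cK_0h+(L_3\cK_0h)\,y',\qquad \cK_0h(z)=-\frac1{2\pi i\,w(z)}\oint_\Ga\frac{w(x)h(x)}{z-x}\,dx,
\end{equation}
where $L_3$ is computed on a slightly larger contour.
\end{lem}

\begin{proof}
By Cauchy's formula, $w(f-\cK_0h)$ is a polynomial of degree at most two. Since $\cK_0h=O(z^{-3})$, the result follows from \eqref{triang}.
\end{proof}

\subsection{The Nekrasov equations}
Put $\tau=\coth y$ and, near $J$, $\Delta=e^{G-V'}-e^{-G}=2e^{-V'/2}\sinh y$. The function $e^y$ is single-valued off $[b,a]$, and $y$ changes sign across this cut. Therefore $\cosh y$ and $\Delta/w$ are holomorphic near $J$.

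Moreover $\Delta/w$ has no zero on $J$. Off $[b,a]$ this follows from \eqref{EL}, on $(b,a)$ from $0<\rho<1$, and at $a$ and $b$ from \eqref{yprime} and $1\pm m\ne0$. At $q=0$ we have $e^{-V'}=0$ and $\Delta/w=-(x+\frac12)^{-2}$. Away from the cuts, \eqref{yprime} shows that $w$ and $e^G$ are holomorphic in $q$ near $[0,q_*]$. So is $e^{-V'}=(q/q_*)e^{-Ax}$. By compactness and symmetry we may thus take $\Ga$ so close to $J\cup(-J)$ that $w/\Delta$ is holomorphic and bounded inside $\Ga_+$, and $w\tau$ is holomorphic and bounded inside $\Ga$, uniformly in $q\in[0,q_*]$.

Define $\kappa$ and $\delta_x$ by
\begin{equation}\label{kd}
\begin{aligned}
\kappa(x)&=0,&\delta_x(z)&=-\log\Big(1-\frac{\hbar^2}{(z-x)^2}\Big)+\frac{A\hbar^2}2,\\
\kappa(x)&=\log\frac{2x+\hbar}{2x-\hbar},&\delta_x(z)&=-\log\Big(1-\frac{\hbar^2}{(z-x)^2}\Big)+\log\Big(1-\frac{\hbar^2}{(z+x)^2}\Big),
\end{aligned}
\end{equation}
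the first line in the unitary case and the second in the half-line case. For points $z_1,\dots,z_k$ outside $\Ga$, where $k\ge0$, write
\[
\Pi=\prod_{i=1}^k\ph(z_i),\qquad \Pi_x=\prod_{i=1}^k\big(\ph(z_i)+\delta_x(z_i)\big).
\]

\begin{lem}\label{nek}
Up to a rational function which is $O(e^{-c_0n})$ near $\Ga$, the function
\begin{equation}\label{loop}
w(x)\Big\langle\frac{\tau(x)+1}2\,e^{\ph(x)-\kappa(x)}\,\Pi_x+\frac{\tau(x)-1}2\,e^{-\ph(x)}\,\Pi\Big\rangle
\end{equation}
extends holomorphically to the interior of $\Ga$.
\end{lem}

\begin{proof}
Let
\[
Y_\la(x)=\prod_{i=1}^n\frac{x-x_i-\hbar/2}{x-x_i+\hbar/2}=e^{-G(x)-\ph(x)+A\mu/2}.
\]
Near $\Ga_+$, the function \eqref{loop} is $w/\Delta$ times
\begin{equation}\label{qq}
\big\langle e^{-V'-\kappa+A\mu/2}\,Y_\la^{-1}\,\Pi_x+e^{-A\mu/2}\,Y_\la\,\Pi\big\rangle.
\end{equation}
Suppose that $\la$ has a particle at $x-\hbar/2$ and none at $x+\hbar/2$. Let $\la'$ be obtained by moving this particle across $x$, together with its mirror image in the half-line case. The move adds $\delta_x$ to $\ph$. Let $\widehat Y$ be the product $Y_\la(x)$ with the moving particles omitted. By \eqref{gas},
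\[
\frac{\wt(\la')}{\wt(\la)}=\widehat Y^{-2}e^{-V'(x)+A(\mu+\mu')/2},\qquad
\operatorname{Res}_xY_\la^{-1}=\hbar\,\widehat Y^{-1}\theta_-,\qquad
\operatorname{Res}_xY_{\la'}=-\hbar\,\widehat Y\theta_+.
\]
Here $\theta_\pm=1$ in the unitary case and $\theta_\pm=2x/(2x\pm\hbar)$ in the half-line case, so that $e^{-\kappa}\theta_-=\theta_+$. All poles of $Y_\la^{\pm1}$ are simple and arise in this way, and the contributions of $\la$ and $\la'$ to the residue of \eqref{qq} cancel.

The only unpaired terms have $\la\in\Lambda$ and $\la'\notin\Lambda$. Such a $\la$ has a particle within $2\hbar$ of $a_0$ or an empty site within $2\hbar$ of $b_0$. This event has exponentially small probability, by Lemma \ref{conc} for a slightly smaller interval. Since $|\widehat Y|^{-1}\le n$ and $e^{-V'}\le1$, the two remaining residues are exponentially small. The argument for $\Ga_-$ is the same after multiplying \eqref{qq} and $\Delta$ by $e^{V'}$ and exchanging the roles of $\la$ and $\la'$.
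\end{proof}

\subsection{Expansion of the moments}
Let $\cM_k(z_1,\dots,z_k)=\langle\Pi\rangle$.

\begin{lem}\label{moments}
For $k\ge1$ there is an asymptotic expansion $\cM_k\sim\sum_{j>k/2}\hbar^j\cM_k^{(j)}$. It is uniform for $q\in(0,q_*]$ and for the $z_i$ in any compact subset of $\widehat\C\setminus(J\cup-J)$. On such a set each coefficient is holomorphic in $q$ in some neighborhood of $[0,q_*]$.
\end{lem}

\begin{proof}
The expression inside the brackets in \eqref{loop} equals $\tau\Pi+\ph(x)\Pi+\cN_x$, where
\begin{equation}\label{N}
\cN_x=\frac{\tau+1}2\Big(e^{\ph(x)-\kappa}\Pi_x-(1+\ph(x))\Pi\Big)+\frac{\tau-1}2\Big(e^{-\ph(x)}-1+\ph(x)\Big)\Pi.
\end{equation}
Since $w\tau$ is holomorphic inside $\Ga$, Lemmas \ref{linear} and \ref{nek} give
\begin{equation}\label{rec}
\cM_{k+1}(\,\cdot\,,z_1,\dots,z_k)=\cK\langle\cN_x\rangle+O(e^{-c_0n}).
\end{equation}

Give each factor $\ph$ degree one and $\hbar$ degree two. As $\kappa=O(\hbar)$ and $\delta_x=O(\hbar^2)$, every term in the Taylor expansion of \eqref{N} has degree at least $k+2$. By \eqref{apriori}, discarding the terms of degree $L$ or more costs $O(n^{-L/8})$. Up to this error, \eqref{rec} expresses any term $\hbar^j\cM_l$ with $l\ge1$ as a finite sum of contour integrals of terms of strictly larger degree.

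Repeat this substitution, each time with contours inside the previous ones. After at most $L$ steps only terms with $l=0$ remain. These are powers of $\hbar$ multiplied by iterated contour integrals. The integrands do not depend on $n$ and are holomorphic in $q$ near $[0,q_*]$. Since $L$ is arbitrary, the lemma follows.
\end{proof}

\section{Continuation of the coefficients to complex $q$}

Lemma \ref{moments} gives holomorphy only near the real segment, because for other values of $q$ the poles of $w\tau$ may reach the contours. We now show that the coefficients depend on $w\tau$ only through its Taylor series at the branch points.

Let $\cR$ be the ring of functions of $q\in(0,q_*]$ which extend to holomorphic functions of $\sqrt q$ in $0<|\sqrt q|<\sqrt R$. By \eqref{nondeg}, the elements $a$, $b$, $a\pm b$ and $1\pm m$ are units of $\cR$. Let
\begin{equation}
\cP_k=\cR\big[z_i^{\pm1},\ w(z_i)^{-2},\ (z_i\pm z_j)^{-1}:\ 1\le i,j\le k,\ i\ne j\big].
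\end{equation}

\begin{lem}\label{ring}
\textup{(i)} The Taylor coefficients of $w\tau$ at $\pm a$ and $\pm b$ belong to $\cR$.

\textup{(ii)} If $f\in w\cP_1$, then $\oint_{\Ga_\pm}f\,dx\in\cR$.
\end{lem}

\begin{proof}
(i) Consider the point $a$; the others are alike. The derivative of $w^2$ at $a$ is the unit $2a(a^2-b^2)$. Integrating \eqref{yprime}, we see that $y-y(a)$ equals $w$ times a power series in $x-a$ with coefficients in $\cR$. Its constant term is the unit $-(1+m)/(a(a^2-b^2))$. Now use $y(a)\in\pi i\Z$ and the fact that $t\coth t$ is a power series in $t^2$.

(ii) By symmetry it suffices to treat $\Ga_+$. Write $f=r/w$ with $r\in\cP_1$. The integral equals $\xi^{-1}\int r(\xi X(v))\,dv$, taken over a vertical segment of length $2\pi$ with $0<\Re v<\Re\ep/2$. For complex $p$ as well as real $p$, the function $X$ takes the values $0$, $\infty$, $\pm e_1$, $\pm e_2$ only where $\Re v\in\frac12(\Re\ep)\Z$. By Lemma \ref{inverse} the integral is therefore holomorphic in $0<|\sqrt q|<\sqrt R$.
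\end{proof}

Let $W_k(z_1,\dots,z_k)$ be the asymptotic series of the joint cumulant of $\ph(z_1),\dots,\ph(z_k)$. By Lemma \ref{moments} it contains only powers $\hbar^j$ with $j>k/2$. Its coefficients belong to $\cH$ in each variable. Put
\begin{equation}
\widetilde W_1=W_1-\tfrac12\kappa,\qquad \widetilde W_2(x,z)=W_2(x,z)+\tfrac12\delta_x(z),\qquad \widetilde W_k=W_k\quad(k\ge3),
\end{equation}
and denote the coefficient of $\hbar^j$ by a superscript $(j)$.

\begin{lem}\label{rational}
For all $j$ and $k\ge1$ we have $\widetilde W_k^{(j)}\in w(z_1)\cdots w(z_k)\,\cP_k$.
\end{lem}

\begin{proof}
\emph{Step 1: the loop equation in terms of cumulants.} Each coefficient in the asymptotic series of \eqref{loop} extends holomorphically inside $\Ga$, since its Cauchy transform vanishes outside $\Ga$. Let $t_1,\dots,t_k$ be commuting variables with $t_i^2=0$. By linearity we may take $\Pi=\exp\sum t_i\ph(z_i)$, and then $\Pi_x=\Pi\exp\sum t_i\delta_x(z_i)$. As formal series,
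\[
\frac{\langle e^{\pm\ph(x)}\Pi\rangle}{\langle\Pi\rangle}=\exp\sum_{l\ge1}(\pm1)^lU_l,\qquad
U_l=\frac1{l!}\sum_{I\subset\{1,\dots,k\}}W_{l+|I|}(\underbrace{x,\dots,x}_l,z_I)\prod_{i\in I}t_i.
\]
Divide \eqref{loop} by $\langle\Pi\rangle$, and multiply it by $\exp(\frac12\kappa-\frac12\sum t_i\delta_x(z_i))$, which is holomorphic inside $\Ga$. We find that
\begin{equation}\label{cumloop}
e^{\mathcal A}\big(w\tau\cosh\mathcal B+w\sinh\mathcal B\big)
\end{equation}
extends holomorphically inside $\Ga$, where
\[
\mathcal A=\sum_{l\text{ even}}U_l,\qquad \mathcal B=\sum_{l\text{ odd}}U_l-\frac\kappa2+\frac12\sum_it_i\delta_x(z_i).
\]
The last two terms of $\mathcal B$ amount to replacing $W$ by $\widetilde W$ in $U_1$.

\emph{Step 2: the poles inside $\Ga$.} We use increasing induction on $j$ and, for fixed $j$, decreasing induction on the number of variables. This is possible because $\widetilde W_k^{(j)}=0$ when $j=0$ or $k$ is large. We must treat $f(x)=\widetilde W_{k+1}^{(j)}(x,z_1,\dots,z_k)$, and we may take the $z_i$ generic. Write $\mathsf w=w(z_1)\cdots w(z_k)$.

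The coefficient of $\hbar^jt_1\cdots t_k$ in \eqref{cumloop} has the form
\begin{equation}\label{coefficient}
wf+w\tau\,T_1+T_2.
\end{equation}
Here $T_1$ and $T_2$ involve only coefficients of order less than $j$, or of order $j$ in more than $k+1$ variables. These are covered by the induction hypothesis.

To set two arguments of a cumulant equal, take the constant term of its Laurent series in their difference. The Taylor coefficients of $w$ at $x$ lie in $w(x)\cP_1$, so this operation preserves the stated form, with one factor $w$ for each argument. In the case of $W_2(x,x)$ the term $\delta$ contributes an element of $\cP_1=w(x)^2\cP_1$. Thus the terms of $\mathcal A$ which occur contain an even power of $w(x)$, and those of $\mathcal B$ an odd power. It follows that $T_1,T_2\in\mathsf w\,\cP_{k+1}$.

By \eqref{coefficient} and Lemma \ref{ring}(i), $wf$ is meromorphic inside $\Ga$, with poles only at $\pm a$ and $\pm b$. Its principal parts at these points lie in $\mathsf w\,\cP_{k+1}$.

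\emph{Step 3: the poles outside $\Ga$.} These come only from $\kappa$ and $\delta$. We remove them by subtracting a function $f_{\rm out}\in w\,\mathsf w\,\cP_{k+1}$.
\begin{itemize}
\item If $k\ge2$, take $f_{\rm out}=0$.
\item If $k=0$, let $wf_{\rm out}$ be the principal part of $-w\kappa^{(j)}/2$ at $0$. It belongs to $\cP_1$ because $w(0)=-ab$ is a unit. By Lemma \ref{ring}(ii), $L_3f_{\rm out}\in\cR$.
\item If $k=1$, write $\delta_x^{(j)}(z_1)/2$ as a constant plus $\partial_xr$, where $r$ is rational in $x$ with poles only at $\pm z_1$. This is possible by \eqref{kd}. Let $\tilde r$ be the sum of the principal parts of $wr$ at $\pm z_1$, and take $f_{\rm out}=\partial_x(\tilde r/w)$. Here $\tilde r\in w(z_1)\cP_2$, and $L_3f_{\rm out}=0$.
\end{itemize}
Let $wf_{\rm in}$ be the sum of the principal parts of $w(f-f_{\rm out})$ at $\pm a$ and $\pm b$. Then $f_{\rm in}\in w\,\mathsf w\,\cP_{k+1}$. As a function of $x$ it has no poles at $\pm z_i$, so Lemma \ref{ring}(ii) gives $L_3f_{\rm in}\in\mathsf w\,\cP_k$.

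\emph{Step 4: the polynomial part.} The function $w(f-f_{\rm out}-f_{\rm in})$ is entire and $O(x^2)$. Hence $f-f_{\rm out}-f_{\rm in}$ is a linear combination of $x/w$, $1/w$ and $y'$. We determine it by applying $L_1$, $L_2$ and $L_3$.

Both $f_{\rm out}$ and $f_{\rm in}$ are $O(x^{-3})$, so $L_1$ and $L_2$ annihilate them. If $k=0$, the numbers $L_if=-\frac12L_i\kappa^{(j)}$ are constants. If $k\ge1$, then $L_if=0$. For $k=1$ this uses the fact, visible in \eqref{kd}, that $x\mapsto\delta_x(z_1)$ is annihilated by all three functionals. By \eqref{triang} and Lemma \ref{ring}(ii), the three coefficients of the linear combination lie in $\mathsf w\,\cP_k$. This completes the induction.
\end{proof}

\section{Proof of Proposition \ref{key} and Theorem \ref{theta}}

Let $\cZ_\Lambda(q)$ be the sum \eqref{Zq} restricted to $\Lambda$. By Lemma \ref{conc}, $\log\cZ_n-\log\cZ_\Lambda$ is exponentially small on $[0,q_*]$. We have $q\partial_q\log\cZ_\Lambda=\langle|\la|\rangle$ and $\hbar^2|\la|=\beta(\int|x|\rho_\la\,dx-\frac14)$. Lemma \ref{moments} therefore gives
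\begin{equation}\label{dlog}
q\partial_q\log\cZ_\Lambda=\sum_{k<L}n^{2-k}\phi_k(q)+O(n^{2-L}),
\end{equation}
where
\begin{equation}\label{phik}
\begin{aligned}
\phi_0&=\beta\Big(\int|x|\rho\,dx-\frac14\Big)=-\frac\beta{2\pi i}\oint_{\Ga_+}x^2y'(x)\,dx-\frac\beta4,\\
\phi_k&=\frac\beta{2\pi i}\Big(\oint_{\Ga_+}-\oint_{\Ga_-}\Big)x\,\widetilde W_1^{(k)}(x)\,dx,\qquad k\ge1.
\end{aligned}
\end{equation}
We may write $\widetilde W_1$ for $W_1$ here because $\kappa$ is holomorphic inside $\Ga$.

Each $\phi_k$ is holomorphic in $q$ near $0$ by Lemma \ref{moments}, and belongs to $\cR$ by Lemmas \ref{ring} and \ref{rational}. Its extension as a function of $\sqrt q$ is thus even and regular at the origin. This means that $\phi_k$ is holomorphic in $|q|<R$. Letting $q\to0$ in \eqref{dlog} shows that $\phi_k(0)=0$. We put
\[
\cF_k(q)=\int_0^q\phi_k(t)\,\frac{dt}t.
\]
For $q\le n^{-L}$ with $L\ge3$, both sides of \eqref{keyexp} are $O(n^{2-L})$, by \eqref{small}. For larger $q$ we integrate \eqref{dlog} from $n^{-L}$ to $q$. This gives \eqref{keyexp} with an extra factor $\log n$ in the error, which is removed by taking one more term.

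It remains to compute $(q\partial_q)^2\cF_0=-\partial_c\phi_0$. Let $\omega(v)=\partial_cG(x)\,dx/dv$, where the derivative in $c$ is taken at fixed $x$. In terms of derivatives at fixed $v$, denoted by dots, $\omega=\dot G\,x_v-\dot x\,G_v$. This function is odd and $2\pi i$-periodic. It is holomorphic in $|\Re v|<\ep$, because $\partial_cG=O(x^{-3})$. Hence $\omega=\sum_{j\ge1}\omega_j\sinh jv$.

On the line $\Re v=\ep/2$ we have $\Re\partial_cG=1/2$, and $x_v$ is imaginary. Comparing imaginary parts by means of \eqref{line} gives $\omega_j=\xi j/(2\cosh^2(j\ep/2))$. Integrating by parts in \eqref{phik}, we conclude that
\[
-\partial_c\phi_0=-\frac{\beta}{\pi i}\oint_{\Ga_+}x\,\partial_cG\,dx=\frac\beta\pi\int_0^{2\pi}x\,\omega\,d\theta
=\frac{\beta\xi^2}2\sum_{j\ge1}\frac{j\sinh(j\ep/2)}{\cosh^3(j\ep/2)}=\frac\beta4\xi^2pH'(p).
\]
This proves Proposition \ref{key}. \qed

\medskip

For Theorem \ref{theta}, take the unitary case with $q=q_*$. Every configuration in $Z_N^U$ is a unique translate of one in $Z_N$, and $\bar\ell=n\mu$. Poisson summation gives
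\begin{equation}\label{poisson}
\frac{Z_N^U(A;\alpha)}{Z_N(A)}=\mathbb E\sum_{k\in\Z}e^{-\frac A2(k+\alpha+n\mu)^2}=\sqrt{\frac{2\pi}A}\sum_{j\in\Z}e^{-2\pi^2j^2/A+2\pi ij\alpha}\,\mathbb E\,e^{2\pi ijn\mu}.
\end{equation}
We show that $n\mu$ is asymptotically Gaussian.

Give $\hbar$ degree one instead of two. Since $\kappa=0$, no substitution in the proof of Lemma \ref{moments} lowers this degree, so $\cM_k=O(\hbar^k)$. Now apply \eqref{rec} with all $z_i=\infty$, where $\ph(\infty)=A\mu/2$ and $\delta_x(\infty)=A\hbar^2/2$. We get
\begin{equation}\label{wick}
\langle\ph\,\mu^k\rangle=k\hbar^2\langle\mu^{k-1}\rangle\,\cK\Big[\frac{\tau+1}2\Big]+O(\hbar^{k+2}).
\end{equation}
Consider the function
\[
f(x)=\frac{x^2-s+4\xi^2S(p)}{2\xi\,w(x)}-\frac12.
\]
It is even, it satisfies $L_2f=0$ by \eqref{pxi}, and it satisfies $L_3f=0$ by \eqref{ode} and \eqref{Sid}. Also $w(f+\frac{\tau+1}2)$ is holomorphic inside $\Ga$. By Lemma \ref{linear}, $f=\cK[\frac{\tau+1}2]$.

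Evaluating \eqref{wick} at infinity, we see that the moments of $n\mu$ under $\langle\cdot\rangle$ converge to those of a centered Gaussian of variance $(1-\xi)/(A\xi)$. The conditioning on $\Lambda$ does not affect the limit in law. Thus the $j$th term of the last sum in \eqref{poisson} tends to $e^{-2\pi^2j^2/(A\xi)+2\pi ij\alpha}$.

At $q=q_*$ we have $c=0$. Hence $A\xi=2\ep$ by \eqref{eta}, and $A=\pi^2H(Q)$ by \eqref{dual}. This equation determines $Q$, since $H$ is increasing on $(0,1)$. The theorem follows from dominated convergence and Theorem \ref{main}. \qed

\appendix

\section{Proof of Lemma \ref{GT}}\label{appGT}

For $N\ge2d+2$, the sequences $\la$ with $|\la|=d$ correspond to the pairs of partitions $(\la^+,\la^-)$ of sizes $d_++d_-=d$, formed by the positive and the negative entries. In these terms
\[
C(\la)=Nd+2\cont(\la^+)+2\cont(\la^-)-(d_+-d_-)^2/N.
\]
Koike's formula \cite{Ko} states that the character of $\la$ at a matrix $U$ is
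\[
\sum_\nu(-1)^{|\nu|}s_{\la^+/\nu}(U)\,s_{\la^-/\nu'}(U^{-1}),
\]
where $\nu'$ is the transpose of the partition $\nu$. By the dual Cauchy identity, this is the result of applying $\exp(-\sum_jj\,\partial_{\mathsf p_j}\partial_{\bar{\mathsf p}_j})$ to $s_{\la^+}(U)s_{\la^-}(U^{-1})$, written in the power sums $\mathsf p_j$ of $U$ and $\bar{\mathsf p}_j$ of $U^{-1}$.

Let $\mathfrak S=\mathfrak S_{d_+}\times\mathfrak S_{d_-}$, and let $\psi$ be its irreducible character indexed by $(\la^+,\la^-)$. At $U=I$ all power sums equal $N$, and we obtain
\[
d_\la=\frac{\psi(\Omega)}{|\mathfrak S|},\qquad
\Omega=\sum_{\sigma\in\mathfrak S}\ \sum_{\text{matchings}}N^{\cyc(\sigma)-2f}\prod_{i=1}^f(-k_i)\ \sigma.
\]
The inner sum is over the partial matchings of the cycles of $\sigma$ described in section 1.1.

The element $\Omega$ is central in the group algebra. So is the sum $\mathcal T$ of all transpositions in $\mathfrak S$, which acts in $\psi$ as $\cont(\la^+)+\cont(\la^-)$. By the Plancherel formula, $[q^d]\cZ_N$ is the sum over $d_++d_-=d$ of the coefficient of the identity in
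\[
\frac1{d_+!\,d_-!}\;\Omega\,e^{-A\mathcal T/N}\,\Omega\;e^{A(d_+-d_-)^2/2N^2}.
\]
There are $d!/(d_+!\,d_-!)$ choices of signs with $d_+$ positive sheets, and $(d_+-d_-)^2=\sum_{j,j'}o(j)o(j')$. Expanding the exponentials therefore gives $1/d!$ times the sum, over all worldsheets of degree $d$, of $N^\chi$ times the weight \eqref{weight}. This sum converges absolutely.

The sheets, the transpositions and the ordered pairs are all labeled, and $\chi$ is additive over connected components. By the exponential formula, the logarithm is the corresponding sum over connected worldsheets. \qed

\section{Proof of Lemma \ref{conc}}\label{appconc}

We follow the usual energy argument for discrete log-gases, as in \cite{BGG1}. The center of mass term in \eqref{gas} is handled by convexity in the quantile function, in the sense of McCann \cite{Mc}.

Suppose that two probability densities $\rho_1,\rho_2\le1$ are at Wasserstein distance at most $\delta$. Replacing $\log|t|$ by $\log\max(|t|,\sqrt\delta)$, we see that
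\begin{equation}\label{pot}
\sup_x\Big|\int\log|x-t|\,\big(\rho_1(t)-\rho_2(t)\big)\,dt\Big|\le C\sqrt\delta.
\end{equation}

\emph{Concentration.} Let $T_\la$ and $T_*$ be the quantile functions of $\rho_\la$ and $\rho$. Then $T_\la(t)=t-\frac12+\hbar\la_i$ on $((n-i)\hbar,(n+1-i)\hbar)$. Both functions belong to the convex set $\mathcal X$ of bounded functions $T$ on $(0,1)$ such that $T(t)-t+\frac12$ is nondecreasing, nonpositive for $t<\frac12$, and nonnegative for $t>\frac12$. On $\mathcal X$ define
\[
\cE(T)=-\iint\log|T(t)-T(t')|\,dt\,dt'+\frac A2\Var T+c\int\big|T(t)-t+\tfrac12\big|\,dt.
\]
Up to a constant, $\cE(T)+\frac A2(\int T)^2$ is the energy \eqref{energy} of the law of $T$, so it is minimized by $T_*$. Since $\int T_*=0$, the derivative of $\cE$ at $T_*$ along any segment in $\mathcal X$ is nonnegative. The first term of $\cE$ is convex on $\mathcal X$ and the last is affine. Hence
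\begin{equation}\label{convex}
\cE(T)\ge\cE(T_*)+\frac A2\Var(T-T_*).
\end{equation}

Averaging $\log|x_i-x_j|$ over the two lattice cells changes it by $O(|i-j|^{-2})$. Thus \eqref{gas} gives
\[
\log\wt(\la)=-\beta n^2\big(\cE(T_\la)-\cE(T_\emptyset)\big)-e(\la)+O(n).
\]
Here $e=0$ in the unitary case. In the half-line case $e(\la)\ge0$, and $e(\la)=O(n\log n)$ if the particles lie in a fixed bounded set.

Choose $\la^*$ by taking, on each of the $n$ intervals, the value of $n(T_*(t)-t+\frac12)$ of least modulus and rounding it toward zero. This configuration is admissible in both cases. It does not increase the last term of $\cE$, and $\|T_{\la^*}-T_*\|_{L^1}=O(\hbar)$. By \eqref{pot}, $\cE(T_{\la^*})\le\cE(T_*)+Cn^{-1/2}$, uniformly in $c$. Together with \eqref{convex}, this gives
\[
\frac{\wt(\la)}{\cZ_n(q)}\le\frac{\wt(\la)}{\wt(\la^*)}\le\exp\Big(-\frac{\beta A}2n^2\Var(T_\la-T_*)+Cn^{3/2}\Big).
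\]
At most $(Cn^3(1+r))^{n/2}$ configurations have $\Var(T_\la-T_*)\le r$. Summing over unit ranges of the variance, we find that the event $\mathcal G=\{\Var(T_\la-T_*)\le n^{-1/4}\}$ has probability at least $1-e^{-n}$ for large $n$.

For $|t-\frac12|<b_0$ we have $T_*(t)=t-\frac12$. So $T_\la-T_*$ is nonpositive on one interval of length $b_0$ and nonnegative on another. Its mean is $\mu$, and therefore $b_0\mu^2\le\Var(T_\la-T_*)$. On $\mathcal G$ we conclude that $\|T_\la-T_*\|_{L^2}\le Cn^{-1/8}$, which is the required Wasserstein bound.

\emph{Confinement.} Let $\la\in\mathcal G$. By \eqref{pot},
\[
\hbar\sum_{x_j\ne x}\log|x-x_j|=\int\log|x-t|\,\rho(t)\,dt+o(1),
\]
uniformly over lattice sites $x$. Also $\mu=o(1)$. Move a particle from $x\ge b_0$ to an empty site $x'>0$, together with its mirror image in the half-line case. The new configuration is admissible, and by \eqref{gas} the weight is multiplied by
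\begin{equation}\label{move}
\exp\Big(n\big[\Phi(x)-\Phi(x')+o(1)(1+x^2+x'^2)\big]\Big).
\end{equation}

Fix $b_0<b_1<b_2<\min b$ and $\max a<a_2<a_1<a_0$. By \eqref{EL} we have $\Phi'(x)\ge c_0x$ on $[b_0,b_2]\cup[a_2,\infty)$. This bound is uniform in $q$, by continuity and because $c\to+\infty$ as $q\to0$. For large $n$, every $\la\in\mathcal G$ has an empty site in $[a_2,a_1]$ and a particle in $[b_1,b_2]$.

If $\la$ has a particle at some $x\ge a_0-\hbar$, move it to such an empty site. If $\la$ has an empty site $x'\in(0,b_0+\hbar]$, fill it with such a particle. In both cases \eqref{move} is at least $e^{c_0n(1+x^2)}$. For given $x$ and $x'$ the move is injective. Summing over these two sites shows that the configurations in question have exponentially small probability. The negative half-line is treated in the same way, and the remaining configurations of $\mathcal G$ belong to $\Lambda$. \qed

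\end{document}
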